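\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{theon}{Theorem}
\theoremstyle{remark}
\newtheorem{ex}[theo]{Example}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Char}{char}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}\def\C{\mathbb C}
\def\P{\mathbb P}\def\O{\mathcal O}\def\X{\mathcal X}
\def\m{\mathfrak m}\def\H{\mathrm H}

\title{Reduction of Kummer Calabi--Yau manifolds modulo 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Calabi--Yau manifolds obtained by the Kummer construction from three or more elliptic curves never have potentially good reduction in residue characteristic $2$. The same holds for all their deformations and all birational Calabi--Yau models. Thus a whole deformation class has bad reduction at $2$, although its members with potentially crystalline cohomology are Zariski dense. The proof is an exact computation of $2$-adic volumes. We also treat the rigid manifolds of Cynk and Hulek in residue characteristic $3$.
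\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $E_1,\dots,E_n$ be elliptic curves over a field of characteristic zero, and let $H\subset\{\pm1\}^n$ be the group of even sign changes. The quotient $(E_1\times\dots\times E_n)/H$ has a projective crepant resolution $\Kum(E_1,\dots,E_n)$, which we call a \emph{Kummer manifold}. It is a Calabi--Yau variety of dimension $n$. For $n=2$ it is the Kummer surface of $E_1\times E_2$. The case $n=3$ is due to Borcea \cite{Bor92}, and the general case to Cynk and Hulek \cite{CH07}.

Now let the ground field $K$ be complete for a discrete valuation, with ring of integers $\O_K$ and perfect residue field $k$. A variety over $K$ has \emph{potentially good reduction} if, after a finite extension of $K$, it is the generic fibre of a smooth proper algebraic space over $\O_K$. Suppose that the $E_i$ have good reduction. If $\Char(k)\ne2$, the resolution can be carried out over $\O_K$. If $\Char(k)=2$, the action of $H$ is wild. Kummer surfaces nevertheless have potentially good reduction. Lazda and Skorobogatov \cite{LS23} proved this when the abelian surface has non-supersingular reduction, and Matsumoto \cite{Mat23} settled the supersingular case. These results agree with the analogue for K3 surfaces of the N\'eron--Ogg--Shafarevich criterion studied in \cite{LM18,CLL19}.

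Our main result is that in higher dimensions the opposite happens for every choice of curves, even when all of them have ordinary reduction.

\begin{theon}\label{main1}
Let $\Char(k)=2$ and $n\ge3$. A smooth proper variety over $K$ with trivial canonical bundle which is geometrically birational to a Kummer manifold of dimension $n$ does not have potentially good reduction.
\end{theon}

This completes the solution of the potential good reduction problem for Kummer manifolds.

\begin{theon}\label{main2}
The variety $\Kum(E_1,\dots,E_n)$ has potentially good reduction if and only if every $E_i$ has potentially good reduction, and either $n\le2$ or $\Char(k)\ne2$.
\end{theon}

For $n\ge3$ the Kummer construction accounts for all deformations. Say that a smooth projective variety over $K$ is \emph{of Borcea type} if, after descent to a subfield that embeds in $\C$, it can be joined to a Kummer manifold of dimension at least $3$ by a chain of smooth projective families over connected bases.

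\begin{theon}\label{main3}
If $\Char(k)=2$, no variety of Borcea type over $K$ has potentially good reduction.
\end{theon}

For example, take the $E_i$ to have complex multiplication. This gives a Zariski dense set of points in the moduli space. Over a suitable number field, the $\ell$-adic cohomology of $\Kum(E_1,\dots,E_n)$ is unramified away from $\ell$ and crystalline at $\ell$, for every $\ell$; see \eqref{coh}. Yet no member of the deformation class has everywhere good reduction over any number field.

It was known that cohomology does not always detect bad reduction of Calabi--Yau threefolds. See Cynk and van Straten \cite{CvS18} for complex degenerations, including an account of the earlier examples of Clemens, Friedman and Morgan, and Chmiel and Oczko \cite{CO23} for $p$-adic fields. Those examples come from approaching a special singular member of a family. In Theorem~\ref{main3} the deformation type alone forces bad reduction.

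The proof uses no models. If $X$ has trivial canonical bundle and good reduction over a $p$-adic field, then Weil's formula \cite{Wei82} shows that the suitably normalised volume of $X(L)$ depends only on the residue field of $L$. As in Batyrev's work \cite{Bat99}, this volume can be computed on any dense open subset. For a Kummer manifold it is a sum, over the quadratic characters of $L^\times$, of products of one-dimensional integrals. We evaluate these integrals in Sections~\ref{sec:ord} and~\ref{sec:ss}, and obtain a closed formula in Theorem~\ref{volume}. For $n=2$ and curves with good reduction, the ramification index of $L$ cancels from the formula. For $n\ge3$ we show that it never does. The final section applies the method to the prime $3$; see Theorem~\ref{three}.

Two further ideas are borrowed from earlier work. Following a volume through ramified extensions is the principle behind the motivic zeta functions of Halle and Nicaise \cite{HN18}, where the extensions are tame. Writing the volume of a quotient as a sum over twists is the basis of the wild McKay correspondence \cite{Yas17}, which Wood and Yasuda \cite{WY17} relate to the existence of resolutions of linear quotients.

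We use volumes only as an obstruction, and we do not obtain a sufficient condition for good reduction of general Calabi--Yau varieties. The method also says nothing about birational models with non-trivial canonical bundle.

\subsection*{Notation and conventions}

For a finite extension $L$ of $\Q_p$ we write $\O$ for the ring of integers, $\m=(\pi)$ for its maximal ideal, $v$ for the valuation with $v(\pi)=1$, and $\F_q$ for the residue field. We put
\[ e=v(p),\qquad r=q^{-1},\qquad |x|=r^{v(x)}. \]
The Haar measure $dx$ gives $\O$ volume $1$. Let $U^0=\O^\times$ and $U^m=1+\m^m$ for $m\ge1$. The \emph{conductor} of a character of $L^\times$ is the least $c\ge0$ such that it is trivial on $U^c$. The trivial character counts as quadratic. The absolute trace of $\F_q$ is $\Tr$. In Sections~\ref{sec:ord}--\ref{sec:vol} we have $p=2$, the field $K$ is finite over $\Q_2$, and $L$ is finite over $K$.

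\section{Integrals in the ordinary and multiplicative cases}\label{sec:ord}

We begin with a consequence of the standard description of squaring on the groups $U^m$; see \cite[Chapter~I, \S5]{FV02}.

\begin{lem}\label{chars}
There are $4q^e$ quadratic characters of $L^\times$. They are as follows.
\begin{enumerate}
\item Two have conductor $0$.
\item For $1\le i\le e$, there are $2(q-1)q^{i-1}$ of conductor $2i$. Their restrictions to $U^{2i-1}/U^{2i}\cong\F_q$ are equally distributed among the non-trivial characters of this group.
\item There are $2q^e$ of conductor $2e+1$. Each sends $1+4y$ to $(-1)^{\Tr\bar y}$ for $y\in\O$.
\end{enumerate}
\end{lem}

Let $E/K$ be an elliptic curve. After enlarging $K$, it has a Legendre parameter $\lambda=\mu^2$ with $\mu\in\O_K$ and $1-\lambda\in\O_K^\times$. Put $s=-\mu/(1-\mu)^2$. The polynomial
\[ f(x)=x\bigl(x+s(x-1)^2\bigr) \]
has roots $0,\mu,\mu^{-1}$, so after a further extension $E$ is the curve $y^2=f(x)$. Put $d=v(s)=v(\mu)\ge0$. We enlarge $K$ so that $d$ is even for every $L$.

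The $j$-invariant of $E$ has valuation $8e-4d$ if $d>0$, and at least $8e$ if $d=0$. So the potential reduction type of $E$ is \emph{supersingular} if $d<2e$, \emph{ordinary} if $d=2e$, and \emph{multiplicative} if $d>2e$. We apply these adjectives to $E$ itself.

For a quadratic character $\chi$ of $L^\times$, define
\[ I(\chi)=\int_L\chi(f(x))\,|f(x)|^{-1/2}\,dx. \]
The next proposition holds for all $E$. When $d\ge2e$, case (3) does not occur, so it determines every $I(\chi)$.

\begin{prop}\label{outer}
Let $\chi$ have conductor $c$.
\begin{enumerate}
\item If $c=0$, then $I(\chi)=(2d+1)(1-r)+2r+4\chi(\pi)r^{1/2}$.
\item If $2\le c\le d$, then $I(\chi)=(2d-2c+1)(1-r)-2r$.
\item If $c\ge d+2$, then $I(\chi)=\int_{U^1}\chi(f(x))\,dx$.
\item If $c=d+1$, then $d=2e$ and
$I(\chi)=r\sum_{x\in\F_q^\times}(-1)^{\Tr(a(x+x^{-1}))}$, where $a$ is the residue of $s/4$. In particular $|I(\chi)|\le2r^{1/2}$.
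\end{enumerate}
\end{prop}

\begin{proof}
Put $z(x)=s(x-1)^2/x$ and $\phi=\chi\,|\cdot|^{-1/2}$. Since $f=x^2(1+z)$, we have $I(\chi)=\int\phi(1+z(x))\,dx/|x|$. We use the identity
\[ z(x)-z(x')=s(x-x')\bigl(1-(xx')^{-1}\bigr). \]
For $m\ne0$ it shows that $z$ is a similarity from the shell $v(x)=m$ onto the shell $v(z)=d-|m|$, carrying $dx/|x|$ to $dz/|z|$. Therefore
\begin{equation}\label{split}
I(\chi)=2\int_{v(z)<d}\phi(1+z)\frac{dz}{|z|}+\int_{\O^\times}\phi(1+z(x))\,dx.
\end{equation}
If $x_0$ is a unit outside $U^1$, then $1-x_0^{-2}$ is a unit. The identity then shows that $z$ is a similarity from $x_0+\m$ onto $z(x_0)+\m^{d+1}$.

Suppose that $c=0$, and put
\[ \theta=\int_\m\phi(y)\,dy=(1-r)\sum_{m\ge1}\bigl(\chi(\pi)r^{1/2}\bigr)^m=r+\chi(\pi)r^{1/2}. \]
The region $v(z)<0$ contributes $\theta$ to the first integral in \eqref{split}. If $d>0$, the shell $v(z)=0$ contributes $1-2r+\theta$, each of the $d-1$ remaining shells contributes $1-r$, and the second integral is $1-r$. If $d=0$, then $1+z(x)$ is a unit on $\O^\times$ outside the two residue discs of $\mu^{\pm1}$, so the second integral is $1-3r+2\theta$. Both cases give (1).

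Suppose that $c\ge2$. Multiplication of $1+z$ by an element of $U^{c-1}$ preserves $|z|$ when $v(z)\le c-2$. As $\chi$ is non-trivial on $U^{c-1}$, each shell with $v(z)\le c-2$ contributes $0$ to the first integral. The shell $v(z)=c-1$ contributes $-r$ if it occurs, and each shell with $v(z)\ge c$ contributes $1-r$. If $c\le d$, the second integral is $1-r$, and we get (2).

If $c\ge d+1$, the first integral vanishes. If $c\ge d+2$, each ball $1+z(x_0)+\m^{d+1}$ is stable under $U^{c-1}$, so the residue discs other than $U^1$ contribute $0$. This gives (3). If $c=d+1$, then $c$ is odd, so $c=2e+1$. Now (4) follows from Lemma~\ref{chars}(3) and Weil's bound for Kloosterman sums.
\end{proof}

\section{Integrals in the supersingular case}\label{sec:ss}

In this section $d<2e$. We must evaluate the integral in Proposition~\ref{outer}(3). The answer turns out to be independent of $E$, up to scaling.

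\subsection{A co-ordinate at a flex}

\begin{lem}\label{flex}
After a finite extension of $K$, the number $\rho=(2e-d)/3$ is an integer, and for all $L$ and $\chi$ we have
\[ \int_{U^1}\chi(f(x))\,dx=r^{\rho}\int_{v(\xi)>-\rho}\chi(1+4\xi^3)\,d\xi. \]
\end{lem}

\begin{proof}
The quadratic polynomial
\[ f(x)-s(x-x_0)^3=(1-2s+3sx_0)x^2+s(1-3x_0^2)x+sx_0^3 \]
has discriminant zero when
\[ (1-3x_0^2)^2-(4/s)\,x_0^3(1-2s+3sx_0)=0. \]
This quartic in $x_0$ has leading coefficient $-3$. Since $v(4/s)>0$, it is integral and reduces to $(x_0+1)^4$. After enlarging $K$ we therefore have $f=\ell^2+s(x-x_0)^3$, with $x_0\in U^1$ and $\ell\in\O_K[x]$ of degree at most $1$. As $f(x_0)$ is a unit, $\ell=\ell_0(1+a(x-x_0))$ with $\ell_0\in\O_K^\times$ and $a\in\O_K$.

Enlarge $K$ to contain $\gamma$ with $4\gamma^3=s/\ell_0^2$, so that $v(\gamma)=-\rho$. Put
\[ \xi=\gamma(x-x_0)\bigl(1+a(x-x_0)\bigr)^{-2/3}. \]
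The binomial series has coefficients in $\Z_2$, so $x\mapsto\xi/\gamma$ is an isometry from $U^1$ onto $\m$. Finally, $f=\ell^2(1+4\xi^3)$.
\end{proof}

\subsection{Cubic sums}

From now on we assume that the residue field of $K$ contains $\F_{16}$, and we write $q=Q^2$ with $Q>0$. For a non-trivial additive character $\psi$ of $\F_q$, put $G(\psi)=\sum_{y\in\F_q}\psi(y^3)$.

\begin{lem}\label{gauss}
Let $\psi(y)=(-1)^{\Tr(ay)}$ with $a\in\F_q^\times$. Then $G(\psi)=-2Q$ if $a$ is a cube, and $G(\psi)=Q$ otherwise. Hence the average of $G(\psi)^t$ over all non-trivial $\psi$ is $m_tQ^t$, where $m_t=((-2)^t+2)/3$.
\end{lem}

\begin{proof}
The sum depends only on $a$ modulo cubes. The curve $w^2+w=y^3$ over $\F_2$ has Frobenius eigenvalues $\pm\sqrt{-2}$, so it has $q+1-2Q$ points over $\F_q$. This gives the value for $a=1$. The other two classes are exchanged by squaring, so they give equal sums. The three values add up to zero by orthogonality.
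\end{proof}

\begin{prop}\label{inner}
Let $\chi$ have conductor $c\ge d+2$. If $c=2e+1$, then $q^\rho I(\chi)=-2/Q$. If $c=2e-2j$, then
\[ q^\rho I(\chi)=\begin{cases} q^{2l}&\text{if }j=3l,\\ q^{2l}G(\psi_\chi)&\text{if }j=3l+1,\\ q^{2l+1}&\text{if }j=3l+2,\end{cases} \]
where $\psi_\chi(\bar y)=\chi(1+4\pi^{-2j-1}y)$.
\end{prop}

\begin{proof}
By Proposition~\ref{outer}(3) and Lemma~\ref{flex}, $q^\rho I(\chi)$ is the integral of $\chi(1+4\xi^3)$ over the shells $v(\xi)=-h$ with $h<\rho$. On such a shell $4\xi^3$ has valuation $m=2e-3h>0$. Cubing is an automorphism of $U^1$, so the distribution of $4\xi^3$ is uniform on cosets of $\m^{m+1}$. The shell therefore contributes $0$ if $m\le c-2$. The integrand is $1$ if $m\ge c$.

Let $c=2e-2j$. The hypothesis $c\ge d+2$ says that $2j+1<3\rho$, so all shells with $m\ge c-1$ lie in the domain of integration. If $3\nmid 2j+1$, none has $m=c-1$, and the integral is $q^{\lfloor2j/3\rfloor}$. If $2j+1=3h$, it is the integral over $v(\xi)\ge-h$, which is $q^{h-1}G(\psi_\chi)$. For $c=2e+1$ we get the integral over $\O$, which is $-2Qr$ by Lemmas~\ref{chars}(3) and~\ref{gauss}.
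\end{proof}

\section{The volume of Kummer manifolds}\label{sec:vol}

Let $E_1,\dots,E_n$ be elliptic curves, and choose $K$ so that the preceding sections apply to each of them. We use the notation $f_i$, $d_i$, $I_i$ accordingly. The quotient $(E_1\times\dots\times E_n)/H$ has the dense open subset
\[ X^\circ\colon\quad z^2=f_1(x_1)\cdots f_n(x_n)\ne0. \]
The form $\omega=dx_1\wedge\dots\wedge dx_n/z$ pulls back to a translation invariant form on the product. By orthogonality of the $4q^e$ quadratic characters,
\begin{equation}\label{fourier}
\int_{X^\circ(L)}|\omega|=\frac{r^e}{2}\sum_\chi\prod_{i=1}^nI_i(\chi).
\end{equation}

Put $b_i=e-d_i/2$ and $b_i^+=\max(b_i,0)$. Thus $b_i\le e$, and $E_i$ is supersingular exactly when $b_i>0$. In that case $2b_i=3\rho_i$, so $b_i$ is divisible by $3$. We normalise the volume by setting
\[ W=q^{\frac23\sum_i b_i^+}\int_{X^\circ(L)}|\omega|. \]
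To state the formula, put
\[ \Lambda(m)=(4m+1)(1-r)-2r,\qquad u_i=(2d_i+1)(1-r)+2r, \]
and for $t\ge0$ define
\[ A_t(3l)=q^{2lt},\qquad A_t(3l+1)=m_tQ^tq^{2lt},\qquad A_t(3l+2)=q^{(2l+1)t}. \]
Note that $m_0=1$, $m_1=0$ and $m_2=2$. Let $t(j)$ be the number of $i$ with $b_i>j$. Finally, let $\tau_i$ be $-2/Q$ if $E_i$ is supersingular, the value in Proposition~\ref{outer}(4) if $E_i$ is ordinary, and $\Lambda(-b_i-\frac12)$ if $E_i$ is multiplicative.

\begin{theo}\label{volume}
We have $W=\tau_1\cdots\tau_n+\sum_{j=0}^{e-1}F(j)+T$, where
\begin{align*}
F(j)&=(1-r)\,r^j\,A_{t(j)}(j)\prod_{i\,:\,b_i\le j}q^{2b_i^+/3}\Lambda(j-b_i),\\
T&=\tfrac12\,q^{-e+\frac23\sum_ib_i^+}\Bigl(\prod_i(u_i+4r^{1/2})+\prod_i(u_i-4r^{1/2})\Bigr).
\end{align*}
\end{theo}

\begin{proof}
Group the terms of \eqref{fourier} by conductor. By Lemma~\ref{chars}, the conductors $2e+1$, $2e-2j$ and $0$ have total weights $1$, $(1-r)r^j$ and $r^e$. For $c=2e-2j$ we have $c\le d_i$ if $j\ge b_i$, and $c\ge d_i+2$ otherwise. Now insert Propositions~\ref{outer} and~\ref{inner}. The character $\psi_\chi$ does not depend on $i$, so Lemmas~\ref{chars}(2) and~\ref{gauss} give the factor $A_{t(j)}(j)$.
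\end{proof}

\begin{ex}\label{ex:ord}
Let all the $E_i$ be ordinary. Give $Z_m=4m(1-r)-4r$ the weight $(1-r)r^m$, for $m\ge0$. The first three moments of this distribution are $0$, $16r$ and $64r(1+r)$. Those of the two values $\pm4r^{1/2}$ with equal weights are $0$, $16r$ and $0$. Since $\Lambda(m)=1+r+Z_m$ and $\Lambda(e+m)=u_i+Z_m$, we find
\begin{align*}
W&=\tau_1\tau_2+1+18r+r^2&&\text{for }n=2,\\
W&=\tau_1\tau_2\tau_3+1+115r+115r^2+r^3-64r^{e+1}(1+r)&&\text{for }n=3.
\end{align*}
The first expression is independent of $e$, as it must be by \cite{LS23}. The second depends on $e$ because the third moments differ.
\end{ex}

\begin{ex}
Let $n=2$ and $b_1=b_2=b>0$. Then $\tau_1\tau_2=4r$, and the terms with $j<b$ add up to $4r(q^{b/3}-1)$. The remaining terms give $q^{b/3}(1+18r+r^2)$, as in Example~\ref{ex:ord}. Hence
\[ W=q^{b/3}(1+22r+r^2). \]
This is the volume of a K3 surface with good supersingular reduction, in agreement with \cite{Mat23}.
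\end{ex}

\section{Good reduction criterion}\label{sec:crit}

\subsection{Volumes of smooth models}

In this subsection $p$ is any prime. Let $A$ be a product of $n$ elliptic curves, and let $H$ be a finite group of automorphisms of $A$ preserving a non-zero invariant $n$-form. This form descends to a form $\omega$ on a smooth dense open subset $X^\circ\subset A/H$. A \emph{good model} of $A/H$ is a smooth proper algebraic space over $\O_K$ whose generic fibre has trivial canonical bundle and is birational to $A/H$.

\begin{lem}\label{weil}
Let $K$ be finite over $\Q_p$, and let $\X$ be a good model of $A/H$. There is an integer $\kappa$ such that, for every finite extension $L/K$ with ramification index $N$ and residue field $\F_q$,
\[ \int_{X^\circ(L)}|\omega|=q^{\kappa N-n}\,\#\X(\F_q). \]
\end{lem}

\begin{proof}
The special fibre is smooth and connected, so the relative canonical bundle of $\X$ has a generator $\omega_0$. The rational map $A\dashrightarrow\X_K$ is defined in codimension $1$. Thus $\omega_0$ pulls back to a non-zero regular form on $A$, and $\omega=a\omega_0$ for some $a\in K^\times$. Proper closed subspaces have measure zero, so the integral is $|a|\int_{\X(L)}|\omega_0|$.

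We have $\X(L)=\X(\O)$. Each $\F_q$-point lifts to an $\F_q$-point of an \'etale chart of $\X$. By Hensel's lemma, the fibre of $\X(\O)\to\X(\F_q)$ over it is isomorphic to $\m^n$, and has volume $q^{-n}$.
\end{proof}

\begin{lem}\label{spread}
Suppose that $A/H$ has a good model over $\O_K$, where $\Char(K)=0$ and $\Char(k)=p$. Then some specialisation of $(A,H)$ to a finite extension of $\Q_p$ also has a good model.
\end{lem}

\begin{proof}
Descend the model to a finitely generated subring $R\subset\O_K$. We may assume that $A$, the action of $H$, the trivialisation of the canonical bundle and an isomorphism between fibrewise dense open subsets are defined over $R[1/ph]$, for some non-zero $h\in R$.

As $p$ is not a unit of $R$, it lies in a maximal ideal $\mathfrak n$. Choose a prime $\mathfrak p\subset\mathfrak n$ that is maximal among those not containing $ph$. Then $R/\mathfrak p$ has dimension $1$ and characteristic $0$, so its fraction field is a number field. The local ring $(R/\mathfrak p)_{\mathfrak n}$ is dominated by the valuation ring of a place above $p$. Base change to the completion of this valuation ring.
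\end{proof}

\begin{lem}\label{laurent}
Let $Q_0>1$ be a power of $p$. If $R\in\Q(Q)$ takes values in $\Z[1/p]$ at all sufficiently large powers of $Q_0$, then $R\in\Q[Q,Q^{-1}]$.
\end{lem}

\begin{proof}
We may assume that $R=Q^aB/C$, with $B,C\in\Z[Q]$ coprime and $C(0)\ne0$. Some non-zero integer lies in the ideal $(B,C)$. For large $m$, the prime-to-$p$ part of $C(Q_0^m)$ divides this integer, and its $p$-part is that of $C(0)$. So $C(Q_0^m)$ is bounded, and $C$ is constant.
\end{proof}

\subsection{The proofs}

\begin{proof}[Proof of Theorem~\ref{main1}]
Suppose that a good model exists over some finite extension of $K$. By Lemma~\ref{spread} we may take $K$ finite over $\Q_2$, and as large as Section~\ref{sec:vol} requires. Let $L/K$ have ramification index $N$ and residue field $\F_q$. Here $N\ge1$ is arbitrary, and $q$ is an arbitrary power of $\#k$. The numbers $e$, $d_i$ and $b_i$ are fixed integer multiples of $N$. By Lemma~\ref{weil},
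\begin{equation}\label{single}
W=P(q)\,q^{\kappa N},\qquad P(q)\in\Z[1/2],
\end{equation}
where $\kappa$ is a constant and $P(q)$ is independent of $N$.

Let $t$ be the number of supersingular curves, numbered so that $0<b_1\le\dots\le b_t$. These numbers cut the range $0\le j<e$ into \emph{segments} on which $t(j)$ is constant. We sum $F(j)$ over each segment, in groups of three consecutive terms when $t(j)>0$. For a polynomial $\Phi$ and $w\ne1$ we have
\begin{equation}\label{sum}
\sum_{l=l_0}^{l_1-1}w^l\Phi(l)=w^{l_1}\widetilde\Phi(l_1)-w^{l_0}\widetilde\Phi(l_0),\qquad
\widetilde\Phi=\sum_{h\ge0}\frac{(-w)^h\Delta^h\Phi}{(w-1)^{h+1}},
\end{equation}
where $\Delta\Phi(l)=\Phi(l+1)-\Phi(l)$. In our situation $w=q^{2t(j)-3}$ if $t(j)>0$, and $w=r$ if $t(j)=0$. Theorem~\ref{volume} therefore gives a finite expansion
\begin{equation}\label{expand}
W=\tau_1\cdots\tau_n+\sum_\nu R_\nu(N,Q)\,q^{\nu N},\qquad R_\nu\in\Q(Q)[N].
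\end{equation}
The exponents $\nu N$ are the values of
\[ \varphi(j)=-j+\tfrac23\sum_i\min(j,b_i^+) \]
at the endpoints of the segments. For fixed $q$, the product $\tau_1\cdots\tau_n$ is a polynomial in $N$, and the functions $N^aq^{\nu N}$ are linearly independent. We may thus compare coefficients in \eqref{single} and \eqref{expand}.

\smallskip
\emph{Case $t\le1$.} The function $\varphi$ is strictly decreasing. It suffices to find $q$ for which the coefficients of $q^{\varphi(0)}=1$ and $q^{\varphi(e)}$ are both non-zero polynomials in $N$. We evaluate these polynomials at $N=1$ and let $q\to\infty$.

On each segment, continue the formula for $F(j)$ to all larger $j$. The resulting series converges. The sum over the segment is the series starting at its left endpoint minus the series starting at its right endpoint.

The coefficient of $1$ is $\tau_1\cdots\tau_n$ plus the series of the first segment starting at $j=0$. This series has non-negative terms, and its first term tends to a limit which is at least $1$. The product $\tau_1\cdots\tau_n$ is positive if all the curves are multiplicative, and tends to $0$ otherwise. So the coefficient is positive for large $q$.

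Let $D$ be the coefficient of $q^{\varphi(e)}$. With $Z_m=4m(1-r)-4r$ as before, we have $\Lambda(e+m-b_i)=u_i+Z_m$. Suppose first that $t=0$, or that $t=1$ and $b_1<e$. Then
\[ D=\tfrac12\sum_\pm g(\pm4r^{1/2})-(1-r)\sum_{m\ge0}r^mg(Z_m),\qquad g(Z)=\prod_{i=1}^n(u_i+Z). \]
This is linear in $g$. On the monomial $Z^h$ it takes the value $0$ if $h\le2$, and $-4^hr+O(r^2)$ if $h\ge3$. All coefficients of $g$ have positive limits, and $\deg g=n\ge3$. Hence $D<0$ for large $q$.

Suppose next that $t=1$ and $b_1=e$. Then $u_1=1+r$. With $g(Z)=\prod_{i\ge2}(u_i+Z)$, we have
\[ D=\tfrac12\sum_\pm(1+r\pm4r^{1/2})\,g(\pm4r^{1/2})-(1-r)\sum_{l\ge0}r^l\bigl(g(Z_{3l})+r\,g(Z_{3l+2})\bigr). \]
Up to $O(r^2)$, the value on $Z^h$ is $0$ if $h\le1$, is $-192r$ if $h=2$, and is $-(8^h+12^h)r$ if $h\ge3$. Since $\deg g=n-1\ge2$, we again have $D<0$ for large $q$.

\smallskip
\emph{Case $t=2$.} Fix $q$ and let $N\to\infty$. The maximum of $\varphi$ is $b_1/3$, so $W=O(N^{n+1}q^{b_1/3})$. All the $F(j)$ are non-negative, and so is $T$. Moreover,
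\[ F(b_1-3)=(1-r)\,q^{b_1/3-1}\prod_{i\ge3}\Lambda(b_1-3-b_i). \]
The product is non-empty because $n\ge3$, and each factor grows linearly with $N$. Hence $Wq^{-b_1/3}$ tends to infinity, at a rate at most polynomial in $N$. This contradicts \eqref{single}.

\smallskip
\emph{Case $t\ge3$.} Define $\nu>0$ by $\nu N=\varphi(b_1)$. By \eqref{single}, the value $R_\nu(1,Q)$ is $0$ or $P(q)$ for each admissible $Q$. By Lemma~\ref{laurent}, $R_\nu(1,Q)$ is a Laurent polynomial. We show that it has a pole at a primitive $(2t-3)$-th root of unity $\zeta$.

Put $g(j)=\prod_{i>t}\Lambda(j-b_i)$. On the first segment we have $F(3l)+F(3l+1)+F(3l+2)=q^{(2t-3)l}\Phi(l)$, where
\[ \Phi(l)=(1-r)\bigl(g(3l)+m_tQ^{t-2}g(3l+1)+Q^{2t-4}g(3l+2)\bigr). \]
This polynomial in $l$ has degree $n-t$ and leading coefficient
\[ 12^{n-t}(1-r)^{n-t+1}\bigl(1+m_tQ^{t-2}+Q^{2t-4}\bigr). \]
We claim that this coefficient does not vanish at $Q=\zeta$. We have $\zeta^2\ne1$ and $\eta:=\zeta^{t-2}\ne1$. For $t=3$ the last factor is $(1-\eta)^2$. For $t\ge4$ we have $|m_t|>2$, so $1+m_t\eta+\eta^2\ne0$. This proves the claim.

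By \eqref{sum}, the contribution of the first segment to $R_\nu(1,Q)$ has a pole of order $n-t+1$ at $\zeta$. Apart from powers of $Q$, the other segments have denominators that are powers of $q-1$, or of $q^{2t'-3}-1$ with $1\le t'<t$. These do not vanish at $\zeta$, because $\zeta^2$ has order $2t-3$. The term $T$ has no pole at $\zeta$ either. So $R_\nu(1,Q)$ has a pole there, a contradiction.
\end{proof}

We now recall the resolution from \cite[Propositions~2.1 and~2.2]{CH07}. Let $X_1=E_1$, with the involution $\sigma_1=-1$. Given $(X_{n-1},\sigma_{n-1})$ with smooth fixed divisor $D_{n-1}$, blow up $X_{n-1}\times E_n$ along $D_{n-1}\times E_n[2]$ and divide by $(\sigma_{n-1},-1)$. The result is $X_n=\Kum(E_1,\dots,E_n)$, with the involution $\sigma_n$ induced by $(1,-1)$.

Assume that all $2$-torsion points are rational. Then $Y_n=X_n/\sigma_n$ is the blowup of $Y_{n-1}\times\P^1$ along four copies of $D_{n-1}$. The divisor $D_n$ is the disjoint union of $D_{n-1}\times\P^1$ and four copies of $Y_{n-1}$. By induction, the geometric $\ell$-adic cohomology of $Y_n$ is a sum of representations $\Q_\ell(-i)$, and
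\begin{equation}\label{coh}
\H^*(X_n)=\H^*(Y_n)\oplus\bigl(\H^1(E_1)\otimes\dots\otimes\H^1(E_n)\bigr).
\end{equation}
Over $\C$ the same holds for Hodge structures.

\begin{proof}[Proof of Theorem~\ref{main2}]
If some $E_i$ has potentially multiplicative reduction, then the monodromy operator on the last summand of \eqref{coh} is non-zero. By smooth and proper base change, $X_n$ does not have potentially good reduction.

Otherwise we may assume that every $E_i$ has good reduction. If $\Char(k)\ne2$, the construction above works over $\O_K$. Its centres are smooth over $\O_K$, and each quotient is by a tame involution whose fixed locus is a smooth divisor. So it gives a smooth projective model. Now let $\Char(k)=2$. The case $n=1$ is trivial, the case $n=2$ is \cite[Theorem~1]{LS23} together with \cite[Theorem~1.2]{Mat23}, and the case $n\ge3$ is Theorem~\ref{main1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
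By Proposition~\ref{deform}, a variety of Borcea type is birational over $\C$ to a Kummer manifold. By spreading out and specialising, the same is true over the algebraic closure of its field of definition. Now apply Theorem~\ref{main1}.
\end{proof}

\section{Kummer manifolds of order three}\label{sec:three}

Let $E$ be the elliptic curve $y^3=1-x^2$, on which $\mu_3$ acts by scaling $y$. Let $H\subset\mu_3^n$ be the kernel of the product map. Cynk and Hulek \cite[Section~3]{CH07} show that $E^n/H$ has a Calabi--Yau resolution. Its transcendental cohomology has rank $2$, and it is rigid for $n\ge3$.

\begin{theo}\label{three}
Let $\Char(k)=3$ and $n\ge3$. A smooth proper variety over $K$ with trivial canonical bundle which is geometrically birational to $E^n/H$ does not have potentially good reduction.
\end{theo}

\begin{proof}
Suppose that a good model exists. By Lemma~\ref{spread} we may assume that $K$ is finite over $\Q_3(\mu_3)$ and that $k\supset\F_9$. Now $e=v(3)$.

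The group $L^\times$ has $9q^e$ characters of order dividing $3$; see again \cite[Chapter~I, \S5]{FV02}. Three are unramified, and $6q^e$ have conductor $3e/2+1$. For each $m$ prime to $3$ with $0<m<3e/2$, there are $3(q-1)q^{m-\lfloor m/3\rfloor-1}$ of conductor $m+1$. Their restrictions to $U^m/U^{m+1}$ are equally distributed among the non-trivial characters.

Take $X^\circ$ to be $z^3=\prod_i(1-x_i^2)\ne0$, with $\omega=dx_1\wedge\dots\wedge dx_n/z^2$. As in \eqref{fourier},
\[ S:=3q^e\int_{X^\circ(L)}|\omega|=\sum_{\chi^3=1}I(\chi)^n,\qquad I(\chi)=\int_L\chi(1-x^2)\,|1-x^2|^{-2/3}dx. \]

Let $\chi$ be unramified, and put $\theta=\chi(\pi)r^{1/3}$. The residue discs of $1$, $-1$ and $\infty$ each contribute $\theta+\theta^2+r$, so $I(\chi)=1+r+3\theta+3\theta^2$. The sum of $I(\chi)^n$ over the three unramified characters is thus a non-zero polynomial $B(r)$ with non-negative integer coefficients.

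Let $\chi$ have conductor $c\ge2$. On $L\setminus\m$, the distribution of $1-x^2$ is invariant under $U^1$, so this region contributes $0$. As in Proposition~\ref{inner}, so does each shell with $0<2v(x)\le c-2$. Hence $I(\chi)=r^{c/2}$ for even $c$. For odd $c$ it is $r^{(c+1)/2}$ times a quadratic Gauss sum, so $I(\chi)=\pm r^{c/2}$. The two signs occur equally often when $c\le3e/2$.

Fix $q$ and let $e\to\infty$. The characters of the largest conductor contribute $O(q^{e-3ne/4})$, which tends to $0$. The remaining conductors give geometric series, one for each of the classes $m\equiv1,2,4,5\pmod 6$. Put $\delta=1$ for even $n$ and $\delta=0$ for odd $n$. Then $S$ tends to
\[ S_\infty=B(r)+3r^{n-1}\,\frac{1+\delta r^{n/2-1}+\delta r^{3n/2-2}+r^{2n-3}}{1+r+\dots+r^{3n-5}}. \]
This limit is finite and positive. Lemma~\ref{weil} then forces $S$ to be independent of $e$, and $S_\infty$ to lie in $\Z[1/3]$. By Lemma~\ref{laurent}, the denominator of the fraction divides its numerator. This is impossible, since $3n-5>2n-3$ for $n\ge3$.
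\end{proof}

\appendix
\section{Deformations of Kummer manifolds}

Here the ground field is $\C$. The following statement is a consequence of standard deformation theory.

\begin{prop}\label{deform}
Every variety of Borcea type is birational to a Kummer manifold.
\end{prop}

\begin{proof}
Let $n\ge3$. By \eqref{coh}, we have $h^1(T_{X_n})=h^{n-1,1}(X_n)=n$. Legendre curves give a smooth projective family of Kummer manifolds over $M=(\P^1\setminus\{0,1,\infty\})^n$. Its period map is an immersion, again by \eqref{coh}. So its Kodaira--Spencer map is an isomorphism, and every small deformation of a Kummer manifold is a Kummer manifold.

Let $Y\subset\P^m$ be of Borcea type. It has trivial canonical bundle, and $\H^1(\O_Y)=\H^2(\O_Y)=0$. Kodaira vanishing gives $\H^1(T_{\P^m}|_Y)=0$, and $Y$ has unobstructed deformations by the Bogomolov--Tian--Todorov theorem \cite{Tia87}. Let $S$ be the connected component containing $Y$ of the Hilbert scheme of smooth subvarieties of $\P^m$. By what we have just said, $S$ is smooth and irreducible, and its universal family is everywhere versal.

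The set of points of $S$ whose fibre is a Kummer manifold is open in the classical topology. It is also the image of a scheme of isomorphisms over $M\times S$, which is a countable union of schemes of finite type. If the set is non-empty, one of these schemes dominates $S$. Thus either every fibre over $S$ has arbitrarily small deformations that are Kummer manifolds, or none does. A smooth projective family of varieties of Borcea type is locally pulled back from such an $S$. Following a chain of families, we see that the first alternative always holds.

Choose a curve germ in $S$ through $Y$ whose generic point lies in the image of the dominant scheme. After a finite base change, it gives a smooth projective scheme over $\C[\![u]\!]$ with special fibre $Y$ and generic fibre $\Kum(E_1,\dots,E_n)$, for elliptic curves $E_i$ over $\C(\!(u)\!)$. By the proof of Theorem~\ref{main2} in residue characteristic $0$, the $E_i$ acquire good reduction after a further base change. We then have a second smooth projective model, whose special fibre is a Kummer manifold. The two special fibres are not ruled, so they are birational by \cite[Theorem~1]{MM64}.
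\end{proof}

\end{document}
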